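# Betti numbers of the tautological ring via 4-spin structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ and all large $g$, the Faber–Zagier relations are shown to be linearly independent and complete in degrees $d\le(\frac12-\varepsilon)g$. The Betti numbers of $R^*(\mathcal M_g)$ are thereby determined in these degrees. The main tool is Witten's 4-spin class, whose relations are used to construct homology classes on the moduli space of curves with a tangent vector.

## 0 Introduction

### 0.1 Overview

Let $R^*(\mathcal M_g)$ and $RH^*(\mathcal M_g)$ be the subrings generated by the $\kappa$ classes in rational Chow and cohomology. From the 4-spin relations, Pandharipande, Pixton and Zvonkine [P19, Theorem 6] obtained
$$\dim R^d(\mathcal M_g)\le |P(d,g-1-d)|,$$
where $P(d,k)$ is the set of partitions of $d$ with at most $k$ parts. Bounds with markings are in [KLLS]. For $d\le (g-1)/2$, the right side is simply the number $|P(d)|$ of all $\kappa$ monomials.

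There are no relations for $d\le g/3$ [MW, B]. The whole ring is known for $g\le23$ by Faber's calculations (see [Pa]), and for $g=25$ by Pixton's disproof of the Gorenstein conjecture [Pi].

Let $\mathsf a(m)$ count the partitions of $m$ with no part among $5,8,11,\dots$, with $\mathsf a(m)=0$ for $m<0$. A prediction going back to Faber and Zagier (see [JP]) is that exactly $\mathsf a(3d-g-1)$ independent relations occur in each degree $d\le(g-2)/2$.

**Theorem 1.** *For every $\varepsilon>0$, there is a $g_0$ such that, for $g\ge g_0$ and $d\le(\frac12-\varepsilon)g$, the Faber–Zagier relations form a basis of the kernel of $\mathbb Q[\kappa_1,\kappa_2,\dots]_d\to H^{2d}(\mathcal M_g)$. In particular,*
$$\dim R^d(\mathcal M_g)=\dim RH^d(\mathcal M_g)=|P(d)|-\mathsf a(3d-g-1).$$

Theorem 1 covers the predicted range except for its last $o(g)$ degrees, which we do not settle. The constant $g_0$ is not made explicit. The formula can fail at $d=g/2$: it gives $2$ for $R^5(\mathcal M_{10})$, which has dimension $3$.

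### 0.2 The Faber–Zagier relations

From now on, coefficients are complex, $\varepsilon<\frac12$, and $\doteq$ denotes equality up to a nonzero constant. We set
$$n=3d-g,\qquad e=g-2d.$$
For $f=\sum_{i\ge0}f_iT^i$, let
$$\mathsf E(f)=f_0^{-\kappa_0}\exp\Big(-\sum_{i\ge1}[\log f]_{T^i}\,\kappa_i\Big).$$
Here $\kappa_0$ is $2g-2$ on $\mathcal M_g$ and $2g-1$ on $\mathcal M_{g,1}$. Equivalently, $\mathsf E(f)$ is the sum over $m$ of $1/m!$ times the push-forward of $\prod\psi_j(1-f(\psi_j))$ from $m$ additional markings. Let
$$A_i=\frac{(6i)!}{(3i)!(2i)!\,16^i},\qquad A=\sum A_iT^i,\qquad B=\sum\frac{6i+1}{6i-1}A_iT^i,$$
and put $\Psi_{3j}=T^jA$ and $\Psi_{3j+1}=T^jB$. For a partition $\sigma$ with no part congruent to $2$ mod $3$, let $\mathsf{FZ}_\sigma$ be the coefficient of $p^\sigma$ in the degree $d$ part of $\mathsf E(A+\sum_{m\ge1} p_m\Psi_m)$, with $\kappa_0=2g-2$.

The *Faber–Zagier relations* are the $\mathsf{FZ}_\sigma$ with $|\sigma|<n$ and $|\sigma|\equiv n-1$ mod $2$. There are $\mathsf a(n-1)$ of them, and they vanish in Chow [PP].

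### 0.3 Curves with a tangent vector

Let $\mathcal M_g^1\to\mathcal M_{g,1}$ be the bundle of nonzero tangent vectors at the marking. On $\mathcal M_g^1$, all $\mathsf{FZ}_\sigma$ with $|\sigma|<n$ vanish. This is [P19, Theorem 5] for $r=3$ and one marking, with $a_1\in\{0,1\}$ chosen according to parity.

**Theorem 2.** *In the range of Theorem 1, the $\mathsf{FZ}_\sigma$ with $|\sigma|<n$ form a basis of the kernel of $\mathbb C[\kappa_1,\kappa_2,\dots]_d\to H^{2d}(\mathcal M_g^1)$.*

### 0.4 Homology classes

Let $\mathcal P=\mathbb C[f_1,f_2,\dots]$, with $f_i$ of weight $i$. Evaluation on $\mathsf E(f)$, with $f_0=1$, identifies the dual of $\mathbb C[\kappa]_d$ with $\mathcal P_d$. Let $S_{g,d}\subset\mathcal P_d$ be the image of $H_{2d}(\mathcal M_g^1)$. The $\kappa$ classes are primitive for the pair-of-pants product [Mi, Mo], so
$$1\in S_{1,0},\qquad S_{g,d}\,S_{g',d'}\subset S_{g+g',d+d'}.$$

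Consider the quartic $H=v^2(v^2+bv+c)$, a root $v_0$ of $v^2+bv+c$, and the series
$$L_k(f)=\sum_i f_i\int_0^{v_0}v^k\frac{(-H)^i}{i!}\,dv,\qquad k=0,1.$$
At $b=0$, $c=-\xi$, $v_0=\sqrt\xi$, they become
$$Y_f=\sum_i f_i\frac{(1/2)_i}{(3/2)_{2i}}\xi^{2i+1/2},\qquad Z_f=\frac12\sum_if_i\frac{i!}{(2i+1)!}\xi^{2i+1},$$
where $(x)_i$ is the rising factorial. For $f_0=1$, define $x_j\in\mathcal P_j$ by inverting $Y=Y_f$:
$$\xi=Y^2+\sum_{j\ge1}x_jY^{4j+2}.$$
Then $\mathcal P=\mathbb C[x_1,x_2,\dots]$. For $\mu\ge2$, expand $L_1^\mu L_0^{-4d-4-\mu}$ in powers of $b$, and let $F_{\mu,d}\in\mathcal P_d$ be the coefficient of $b^{\mu-2}c^{-1}$.

**Theorem 3.** *For $d\ge1$ and $\mu\ge2$, we have $x_d\in S_{2d+1,d}$ and $F_{\mu,d}\in S_{2d+2,d}$.*

### 0.5 Plan of the paper

Theorem 3 is proven in Section 1. The differentials of the $F_{\mu,d}$ at $f=A$ are studied in Section 2. In Section 3, products of the classes of Theorem 3 are shown to detect everything claimed in Theorem 2. There we work modulo the stabilization class and a class of genus 3, as in the secondary stability theorem of [GKR]. In Section 4, the $\mathsf{FZ}_\sigma$ of the wrong parity are shown to be independent on $\mathcal M_g$.

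## 1 Homology classes from the 4-spin theory

### 1.1 Hodge integrals

For positive $k_i$ with sum $g-2+m$, we have [GP, LX]
$$\int_{\overline{\mathcal M}_{g,m}}\psi_1^{k_1}\cdots\psi_m^{k_m}\lambda_g\lambda_{g-1}=C_g\frac{(2g-3+m)!}{\prod(2k_i-1)!!},\qquad C_g\ne0.$$
By the string equation, one $k_i$ may be $0$. Put
$$s_f=\sum_i\frac{f_iz^{2i+1}}{(2i+1)!!},\qquad X=\frac{z^2}2,$$
so that $\partial_Xs_{Tf}=s_f$. Summing the binomial series gives
$$\int_{\overline{\mathcal M}_g}\mathsf E(f)\lambda_g\lambda_{g-1}\doteq\operatorname*{Res}_{z=0}\frac{dX}{s_f^{2g-2}},\qquad
\int_{\overline{\mathcal M}_{g,1}}\mathsf E(f)\phi(\psi)\lambda_g\lambda_{g-1}\doteq\operatorname*{Res}_{z=0}\frac{ds_\phi}{s_f^{2g-1}}.\tag{1}$$

**Lemma 1.1.** *If $\beta\in RH^{g-1-d}(\mathcal M_{g,1})$ and $\psi\beta=0$, then $\int\mathsf E(f)\beta\lambda_g\lambda_{g-1}\in S_{g,d}$.*

*Proof.* The image of $H^*(\overline{\mathcal M}_{g,1})$ in $H^*(\mathcal M_{g,1})$ is the pure cohomology. The kernel is spanned by push-forwards from the boundary [D, §8.2], where $\lambda_g\lambda_{g-1}$ vanishes. So $\alpha\mapsto\int\alpha\beta\lambda_g\lambda_{g-1}$ is defined on pure classes and kills their $\psi$-multiples. By the Gysin sequence and strictness of weights, a pure class vanishing on $\mathcal M_g^1$ is such a multiple. ∎

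### 1.2 The shifted 4-spin class

At a simple critical point $v_*$ of $H$, let $\langle\phi\rangle\in\mathbb C[[T]]$ be the formal Gaussian expansion of $\int\phi\,e^{(H-H(v_*))/T}dv$, normalized so that $\langle1\rangle=1+O(T)$. Integration by parts gives $\langle H'\phi\rangle=-T\langle\phi'\rangle$.

**Lemma 1.2.** *Let $\chi=1+\pi v$, with $\pi$ a formal variable, and let $\phi\in\mathbb C[b,c,v]$ have degree at most 2 in $v$. Every coefficient in $\pi$ of*
$$\sum_{H'(v_*)=0}H''(v_*)^{g-1}\,\mathsf E(\langle\chi\rangle)\,\langle\phi\rangle(\psi)\in H^*(\mathcal M_{g,1})\tag{2}$$
*is a polynomial in $b,c$.*

*Proof.* We use the description of the $R$-matrix by oscillating integrals [G]. After translating $v$, write $H=v^4-t_2v^2-t_1v+t_2^2/8-t_0$. The 4-spin potential in [P19, §0.5] identifies the Frobenius algebra at $(t_0,t_1,t_2)$ with $\mathbb C[v]/H'$. The flat basis is $\phi_0=1$, $\phi_1=v$, $\phi_2=v^2-t_2/4$. The idempotents have squared norms $4/H''(v_*)$, and the Euler field acts by $-H$.

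Divide $H\phi_a=h_aH'+\rho_a$ with $\deg\rho_a\le2$. Then $h_a'=\frac{a+1}4\phi_a$, so
$$T\partial_T\langle\phi_a\rangle=\tfrac{a-1}4\langle\phi_a\rangle+T^{-1}\big(H(v_*)\langle\phi_a\rangle-\langle\rho_a\rangle\big).$$
This is the recursion of [P19, §2.3], written for $R^{-1}$. Hence the idempotent components of $R^{-1}\phi$ are the series $\langle\phi\rangle$.

Take the shifted Witten class with insertions $\phi,v,\dots,v$. Multiply by $\psi$ at the last $\mu$ markings, forget these markings, and restrict to $\mathcal M_{g,1}$. In Teleman's graph sum [T], rational tails are killed by the $\psi$ factors, so only the graph without edges remains. In each degree, the result is a nonzero multiple of the $\pi^\mu$ coefficient of (2). The shifted class is polynomial in the $t_a$. ∎

### 1.3 Proof of Theorem 3

Take $\phi=H'/v$. At the two nonzero critical points, $\langle\phi\rangle=T\langle v^{-2}\rangle$. Let
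$$\Xi=\sum_{v_*\ne0}H''(v_*)^{g-1}\big[\mathsf E(\langle\chi\rangle)\langle v^{-2}\rangle(\psi)\big]_{g-1-d}.$$
Give $b,c$ weights $1,2$, and expand in $b$ at fixed $c\neq0$.

Let $g=2d+2$. In degree $g-d$, the $\pi^\mu$ coefficient of (2) is a polynomial of weight $\mu-4$, so it has no $b^{\mu-2}$ term. The contribution of $v_*=0$ is $O(b^\mu)$, because there $\langle v\rangle=O(b)$. Thus $\beta=[\Xi]_{\pi^\mu b^{\mu-2}}$ satisfies $\psi\beta=0$.

To evaluate the functional of Lemma 1.1, set
$$G(v)=\sum_if_i\int_0^v\frac{(H(v')-H(v))^i}{i!}\chi(v')\,dv',\qquad
\omega=\frac{d(v_1^{-1}-v_2^{-1})}{(G(v_1)-G(v_2))^{2g-1}}.$$
We regard $\omega$, expanded in $\pi,f_1,f_2,\dots$, as a form on the curve $(H(v_1)-H(v_2))/(v_1-v_2)=0$. Near $(v_*,v_*)$, use the coordinate $z$ with $H-H(v_*)=-z^2/2$. Then
$$G(v_1)-G(v_2)=2(-H''(v_*))^{-1/2}s_{f\langle\chi\rangle}.$$
By (1), $\int\mathsf E(f)\,\Xi\,\lambda_g\lambda_{g-1}$ is proportional to the sum of the residues of $\omega$ at the two points $(v_*,v_*)\ne(0,0)$, taken in weight $d$ in $f$.

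The other residues of the $\pi^\mu$ coefficient are as follows.

- The residues at infinity sum to a polynomial in $b,c$ of weight $\mu-4$.
- The residue at $(0,0)$ is $O(b^\mu)$, since the $\pi$ term of $G$ is even when $b=0$.
- For each root $v_0$, the residues of $\omega$ at $(0,v_0)$ and $(v_0,0)$ both equal $(2g-1)G(v_0)^{-2g}$.

Only the last ones contribute to $b^{\mu-2}$. The two roots contribute equally, by the symmetry $(v,b,\pi)\mapsto-(v,b,\pi)$. Since $G(v_0)$ is $L_0+\pi L_1$ evaluated on $f(-T)$, the functional is a nonzero multiple of $F_{\mu,d}$.

Now let $g=2d+1$ and $b=\pi=0$. At $v_*\ne0$, integrate in the variable $v^2-v_*^2$. After rescaling $T$, we find that $\langle1\rangle$ is the series $\boldsymbol B_{4,0}$ of [P19], and that $\langle v^2\rangle$ is proportional to $\boldsymbol B_{4,0}+\boldsymbol B_{4,2}$. So $\psi\,\Xi=0$ by [P19, Theorem 5] with $r=4$ and $a_1=0,2$. Apply the residue theorem on the component $v_1^2+v_2^2=-c$. The residues at infinity have negative weight and vanish. What remains is the weight $d$ part of $Y_f^{-4d-2}$, which is proportional to $x_d$ by Lagrange inversion. ∎

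## 2 The point $f=A$

### 2.1 Coordinates

For $m\equiv2$ mod $3$, set $\Psi_m=\sum_iA_iT^i/(6i-2m+1)$. Let $\xi=w^2-w^6$. By Lagrange inversion, $Y_f=w^{4m+1}$ when
$$f_i=(4m+1)A_i\prod_{l=1}^m\frac{i-l+1}{3i-l+1/2}.$$
For every $m$, the ratio $[\Psi_m]_{T^i}/A_i$ is a rational function of $i$, bounded at infinity. Its poles are simple, lie among $(2l-1)/6$ for $1\le l\le m$, and include the last of these. Hence $Y_{\Psi_m}$ is $w$ times a polynomial in $w^4$ of degree exactly $m$.

Let $\mathcal O=\mathbb C[[p_1,p_2,\dots]]$ with $p_m$ of weight $m$. The *order* of an element is its lowest weight. Evaluate $\mathcal P$ on $f/f_0$, where $f=A+\sum_{m\ge1}p_m\Psi_m$. Then $Y=w(1+\sum h_mw^{4m})$, and $h_m$ has leading form $h_m^0\doteq p_m$. The formula
$$x_j=\tfrac1{4j+2}\operatorname*{Res}_{w=0}Y^{-4j-2}(2w-6w^5)\,dw$$
shows that $x_j$ has order $j-1$. Its leading form $x_j^0$ is given by
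$$\xi_0(Y):=\sum_{j\ge1}x_j^0Y^{4j+2}=-w^6\quad\text{for}\quad Y=w\Big(1+\sum h_m^0w^{4m}\Big).\tag{3}$$
So $x_1$ is a unit, and the $y_j=x_{j+1}/x_1^{j+1}$ are coordinates on $\mathcal O$ of order $j$. We embed $\mathcal P_d$ in $\mathbb C[y]$ by $F\mapsto F/x_1^d$.

Let $\mathfrak m$ be the maximal ideal, let $\mathfrak z=(p_m:m\equiv2\bmod 3)$, and let $I_n=\mathfrak z+\mathcal O_{\ge n}$. The annihilator of the $\mathsf{FZ}_\sigma$ with $|\sigma|<n$ is $\mathcal P_d\cap I_n$. Therefore $S_{g,d}\subset I_n$, and Theorem 2 is equivalent to
$$\mathcal P_d\to\mathcal O/I_n\ \text{ is onto},\qquad S_{g,d}=\mathcal P_d\cap I_n.\tag{4}$$

### 2.2 The conic

Put $54X=1-\cos3\theta$ and $u=\cos\theta$. The hypergeometric expansion of $\sin(a\arcsin x)$ gives $s_A\doteq\sin\theta$ and $s_B\doteq\sin2\theta$. Integration in $X$ sends $\sin l\theta$, for $3\nmid l$, to a combination of $\sin(l\pm3)\theta$. Hence, for $m\not\equiv2$ mod $3$,
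$$s_{\Psi_m}=\sin\theta\cdot(\text{a polynomial in }u\text{ of exact degree }m\text{ and parity }m).\tag{5}$$
Also $Z_f\doteq s_f$ at $X=\xi^2/4$, where $u=1-\frac32w^4$.

The defining series give
$$4Y_{Tf}''=(2\xi\partial_\xi+1)Y_f,\qquad 2Z_{Tf}'=\xi Z_f.$$
Thus $Y=\sum c_\nu\xi^\nu$ corresponds to $Z=\sum\rho_\nu c_\nu\xi^{\nu+1/2}$, where
$$\rho_\nu\ne0,\qquad\frac{\rho_{\nu+2}}{\rho_\nu}=\frac{(\nu+1)(\nu+2)}{(\nu+1/2)(\nu+5/2)}.\tag{6}$$
For $m\not\equiv2$ mod $3$, the top terms of $Y_{\Psi_m}$ and $Z_{\Psi_m}$ at $w=\infty$ satisfy the same equations. So they are related by (6) as well, with $\nu=(4m+1)/6$. We have
$$F_{2,d}\doteq\operatorname{Res}Z^2Y^{-4d-6}d\xi.\tag{7}$$
The class of $F_{2,d}$ in $I_{d-2}/I_{d-1}$ is obtained by substituting these top terms and $\xi=-w^6$ in (7).

### 2.3 The series $L_k$

Let $\delta=b^2/4-c$ and $v_0=-b/2+\sqrt\delta$. Put
$$\Lambda(\zeta)=\zeta^4+b\zeta+\delta\zeta^{-2},\qquad\omega_0=\zeta,\qquad\omega_1=-\zeta^4/4-b\zeta/2.$$
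For large $\alpha$, give the sign $+$ to the three roots of $\Lambda=\alpha$ near $\sqrt{\delta/\alpha}$ and $\pm\alpha^{1/4}$. Give the sign $-$ to the other three. Write $\operatorname{tr}\omega=\frac12\sum\pm\,\omega(\zeta)$.

**Lemma 2.1.** $\operatorname{tr}\omega_k=\sum_iA_iL_k(T^i)\,\alpha^{-3i-1/2}$.

*Proof.* We may assume $b/2>\sqrt c>0$. Lagrange inversion at $0$ and $\infty$ gives
$$\operatorname{tr}\omega_k=\sum_{l\text{ odd}}\frac{\alpha^{-l/2}}l(\operatorname{Res}_0+\operatorname{Res}_\infty)\Lambda^{l/2}d\omega_k.$$
For $\eta=\zeta^3+b/2$, we have $\Lambda=(\eta^2-c)/\zeta^2$ and $d\omega_k=(-\eta)^kd\zeta$. So only $l=6i+1$ with $i\ge0$ contributes, with coefficient
$$\frac1{6i+1}(\operatorname{Res}_{b/2}+\operatorname{Res}_\infty)\frac{(\eta^2-c)^{3i+1/2}(-\eta)^k\,d\eta}{(\eta-b/2)^{2i+1}}.$$
For $k=0$, this is $4^i\partial_b^{2i}G/((6i+1)(2i)!)$, where $G$ is $\delta^{3i+1/2}$ minus its polynomial part at $b=\infty$.

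On the other hand,
$$L_0(T^i)=\frac{\partial_b^{2i}}{(3i)!}\int_0^{v_0}(-v^2-bv-c)^{3i}dv=\frac{\partial_b^{2i}G}{(3/2)_{3i}}.$$
Indeed, the integral equals $\int_{b/2}^{\sqrt\delta}(\delta-\eta^2)^{3i}d\eta$ and tends to $0$ as $b\to\infty$. Since $A_i=(1/2)_{3i}/((1/2)_i\,i!)$, the case $k=0$ follows.

For $k=1$, both sides vanish at $c=0$. On each side, $\partial_c$ of the expression for $k=1$ equals $\partial_b$ of the expression for $k=0$. ∎

The primitive $\operatorname{tr}\int\Lambda^md\omega_k$ has derivative $\alpha^m\partial_\alpha\operatorname{tr}\omega_k$. Take the branch which is odd in $\alpha^{1/2}$. From now on, let $\alpha=1$ and let $b,c$ be small. For $m\equiv2$ mod $3$, Lemma 2.1 gives
$$L_k(A+2m\Psi_m)=\operatorname{tr}\int\Lambda^md\omega_k.\tag{8}$$

Let $L=L_0(A)$. Grouping the roots by sign factors $\zeta^6+b\zeta^3-\zeta^2+\delta$ as
$$\Big(\zeta^3-L\zeta^2+\tfrac{1+t}2L^2(\zeta+\tau L)\Big)\Big(\zeta^3+L\zeta^2+\tfrac{1-t}2L^2(\zeta-\tau L)\Big).$$
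This shape is forced by the vanishing of the coefficients of $\zeta^5,\zeta^4,\zeta$. The other coefficients and Newton's identities give
$$L^{-4}=\Pi:=\frac{t^2-1}4-\tau,\qquad b=L^3t(1+\tau),\qquad\delta=L^6\tau^2\frac{t^2-1}4,\qquad L_1(A)=-\frac{L^4t}4.\tag{9}$$

### 2.4 The differentials

**Proposition 2.2.** *For $d\ge3$, every $p_m$ with $m\equiv2$ mod $3$ is a linear combination of the $F_{\mu,d}$ modulo $\mathfrak m\mathfrak z+\mathcal O_{\ge d-2}$.*

*Proof.* By Theorem 3, $F_{\mu,d}\in I_{d-2}$. It suffices to prove that the vectors $(\partial F_{\mu,d}/\partial p_m(0))_{\mu\ge2}$ are independent for $m=3j+2\le d-3$.

With $g=2d+2$ and $U=L_1/(bL_0)$, we have
$$F_{\mu,d}\doteq\operatorname{Res}\operatorname{Res}\,L_0^{-2g}U^\mu\,b\,db\wedge dc.$$
The residue is taken along $v_0=0$ and $b/v_0=0$. At $f=A$, we have $U=-1/(4(1+\tau))$, and these divisors are $t=\infty$ and $\tau=-1$. By (9),
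$$\Omega:=L^{-2g}\,b\,db\wedge dc=-\tfrac12\Pi^{d+1}d(b^2)\wedge d\delta$$
is $t\,\Pi^{d-3}$ times a polynomial form in $t,\tau$. Its lowest term in $\tau$ is proportional to $\tau\,t(t^2+2)(t^2-1)^{d-2}dt\wedge d\tau$.

Since $F_{\mu,d}(A)=0$, we may differentiate in the direction $A+2m\Psi_m$. Write $\dot L_k$ for (8), and $\varrho_k=\operatorname{Res}_0\Lambda^md\omega_k$. The primitive in (8) is $\varrho_k\log\zeta$ plus a polynomial in $\zeta$, $b$ and $\delta\zeta^{-2}=\alpha-\zeta^4-b\zeta$. Moreover,
$$\operatorname{tr}\log\zeta=\tfrac12\log\frac{t+1}{t-1}.$$
By homogeneity, the non-logarithmic part of $t\dot L_k/L_k$ is $\Pi^{-m}$ times a polynomial in $t,\tau$. So is $t\varrho_k/L_k$. As $m\le d-3$, the non-logarithmic part has no residue at $t=\infty$. The logarithm turns that residue into an integral over $-1\le t\le1$.

Define polynomials in $\tau$ by
$$G_0\,d\tau=\int_{-1}^1\frac{\varrho_0}{L_0}\,\Omega,\qquad G_1\,d\tau=\int_{-1}^1\Big(\frac{\varrho_1}{L_1}-\frac{\varrho_0}{L_0}\Big)\Omega.$$
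Up to nonzero factors depending on $\mu$ alone or on $m$ alone, the derivative is
$$\operatorname*{Res}_{\tau=-1}\frac{\mu G_1-2gG_0}{(1+\tau)^\mu}d\tau=\operatorname*{Res}_{\tau=-1}\frac{K_m\,d\tau}{(1+\tau)^\mu},\qquad K_m=((1+\tau)G_1)'-2gG_0.$$
We must therefore show that the $K_m$ are independent modulo constants.

Modulo $\delta^{j+2}$,
$$\varrho_0=\binom m{j+1}b^{2j+1}\delta^{j+1},\qquad\varrho_1=-\frac b2\varrho_0.$$
So $\varrho_1/L_1=2\varrho_0/L_0$ to lowest order in $\tau$. Both $G_0$ and $G_1$ then start with a nonzero multiple of
$$\tau^{2j+3}\int_{-1}^1t^{2j+2}(t^2+2)(1-t^2)^{d-m+j-1}dt.$$
The integral is positive. Thus $K_m$ vanishes at $\tau=0$ to order exactly $2j+2$, which proves the independence. ∎

## 3 Proof of Theorem 2

### 3.1 Polynomial series

**Lemma 3.1.** *Let $\xi\in Y^2\Bbbk[Y^4]$ be a polynomial over an algebraically closed field of characteristic 0. Suppose it has degree $N=4a+2\ge10$ and vanishes at $0$ to order $o\in\{2,6\}$. Write the local inverse as $Y=\sum c_\nu\xi^\nu$. If $o=6$, assume $c_\nu=0$ for $\nu\in\frac12+\mathbb Z$. Let $Z=\sum\rho_\nu c_\nu\xi^{\nu+1/2}$, with $\rho_\nu$ as in (6). Then $Z^2\,d\xi/dY$ is not a polynomial in $Y$.*

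*Proof.* We use Eisenstein's integrality argument. If the claim fails, all $c_\nu$ and $\rho_\nu c_\nu$ lie in a finitely generated subring of $\Bbbk$. Enlarge it to contain $1/6$, the coefficients of $\xi$, and the initial values $\rho_{\nu_0}^{\pm1}$, where $\nu_0\in\{\frac12,\frac16,\frac56\}$. Make the two extreme coefficients of $\xi$ invertible, and adjoin an $o$-th root of the lowest one. The ring maps to $\overline{\mathbb F}_p$ for every large prime $p$.

Let $k_0$ be whichever of $2a-1$ and $2a-3$ is $3$ mod $4$. It is coprime to $N$ and less than $N/2$. Choose a large prime $p\equiv1$ mod $4$ with $k_0p\equiv1$ mod $2a+1$. Then $m=(k_0p-1)/N$ is an odd integer.

Let $k\in\{3,7,\dots,k_0\}$ and $\nu=kp/o-m$. We claim that $c_\nu$ reduces to $0$. If $o=6$ and $3\mid k$, this is assumed. Otherwise, write $\nu=2i+\frac12$. Then
$$\frac{\rho_\nu}{\rho_{\nu_0}}=\prod_{l=i_0}^{i-1}\frac{(l+3/4)(l+5/4)}{(l+1/2)(l+3/2)},\qquad i_0\in\{0,\pm\tfrac16\}.$$
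Each linear factor is $O(p)$, so has valuation at most 1.

Place residues mod $p$ on the circle $\mathbb R/\mathbb Z$ by dividing by $p$. The numerator vanishes once near $\frac14$ and once near $\frac34$. The denominator vanishes twice near $\frac12$. The index starts near $0$, $\frac16$ or $\frac56$. It ends at $i\equiv(3p-1-2m)/4$, which is near $\frac34-\frac{k_0}{2N}\in(\frac12,\frac34)$. So the product has valuation $-1$, which proves the claim.

By Lagrange inversion, $\operatorname{Res}_0\,\xi^m(\xi^{-k/o})^p\,dY=o\nu c_\nu$ reduces to $0$. In characteristic $p$, the second factor is $Y^{-kp}$ times a unit series in $Y^{4p}$. Induction on $k$ shows that the coefficient of $Y^{kp-1}$ in $\xi^m$ vanishes. For $k=k_0$, this is the top coefficient, a contradiction. ∎

### 3.2 Nilpotence

Consider the bigraded ring $S=\bigoplus S_{g,d}\,q^g\subset\mathcal P[q]$. Its elements
$$\mathbf x_0=q,\qquad\mathbf x_j=q^{2j+1}x_j,\qquad\mathbf F_{\mu,j}=q^{2j+2}F_{\mu,j}$$
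have $e=1,1,2$ respectively. Let $S'$ be generated by all the $\mathbf x_j$ and by the $\mathbf F_{\mu,j}$ with $j\ge2/\varepsilon$.

**Proposition 3.2.** *Every $\mathbf x_j$ is nilpotent in $S'/(q,\mathbf x_1)$.*

*Proof.* Otherwise, there is a valuation, nonnegative on $S'$, which is positive on $\mathbf x_0,\dots,\mathbf x_{k-1}$ and zero on $\mathbf x_k$ for some $k\ge2$. Extend it to an algebraic closure of the fraction field.

Take the lower convex hull of the points $(j,\operatorname{val}\mathbf x_j)$ with $j\le k$. Its edge over $[1,2]$ lies on a line $j\mapsto\gamma_0-j\gamma_1$ with $\gamma_1>0$ and $\gamma_0\le k\gamma_1$. Rescale by the two gradings, so that valuations change by $d\gamma_1-e\gamma_0$. Afterwards:

- all $\mathbf x_j$ are integral, and those with $j>k$ reduce to $0$;
- $\mathbf x_0$ or $\mathbf x_1$ is a unit, and so is some $\mathbf x_j$ with $j\ge2$;
- all $\mathbf F_{\mu,j}$ with $j$ large reduce to $0$.

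If $q$ is a unit, then $\xi(Y)$ reduces to a polynomial of degree at least 10. By (7), $Z^2d\xi/dY$ also reduces to a polynomial. This contradicts Lemma 3.1 with $o=2$.

Suppose instead that $q$ reduces to $0$. Then $\mathbf x_1$ is a unit, and $y_j/q^j=\mathbf x_{j+1}/\mathbf x_1^{j+1}$ has a reduction $\bar y_j$. For $G\in\mathbb C[y]$ of order at least $l$, the element $G/q^l$ reduces to the weight $l$ part of $G$ evaluated at $\bar y$.

By Proposition 2.2 and Nakayama's lemma, $I_l=(F_{\mu,l+2})_\mu+\mathcal O_{\ge l}$. For large $l$, every polynomial in $I_l$ is therefore divisible by $q^l$ in the valuation ring. The same follows for all $l$, since $I_l=I_{l'}+\mathcal O_{\ge l}$ for $l'\ge l$.

Applied to truncations of $p_m$, this shows that the leading form of $p_m$ vanishes at $\bar y$ for $m\equiv2$ mod $3$. It also shows that the class of $F_{2,j}$ in $I_{j-2}/I_{j-1}$ vanishes at $\bar y$ for large $j$. By (3) and (7), the value of $\xi_0$ at $\bar y$ contradicts Lemma 3.1 with $o=6$. ∎

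### 3.3 Saturation

Choose finitely many of the generators $\mathbf F_{\mu,j}$ of $S'$, and let $\mathcal A$ be generated by these and all the $\mathbf x_j$. By Proposition 3.2, we may arrange that the $\mathbf x_j$ with $j<1/\varepsilon$ are nilpotent in $\mathcal A/(q,\mathbf x_1)$. Call $e-\varepsilon d$ the *excess* of a homogeneous element. All other generators have excess at most $0$.

**Lemma 3.3.** *There is a constant $C$ such that:*

1. *$\mathcal A$ is generated as a $\mathbb C[q,\mathbf x_1]$-module by homogeneous elements of excess at most $C$;*
2. *every homogeneous $G\in\mathcal A[q^{-1}]\cap\mathcal A[\mathbf x_1^{-1}]$ of excess greater than $C$ lies in $\mathcal A$.*

*Proof.* The ring $\mathcal A$ is a polynomial ring, in variables $\mathbf x_j$ of negative excess, over a finitely generated algebra $\mathcal A_0$. The excess is bounded above on $\mathcal A_0/(q,\mathbf x_1)$, and hence on every finite module over it. So the Koszul homology $H_i(q,\mathbf x_1;\mathcal A)$ vanishes in excess greater than some $C$. The case $i=0$ gives the first claim.

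If $G\notin\mathcal A$, some multiple $G'=q^a\mathbf x_1^bG$ lies outside $\mathcal A$ while $qG'$ and $\mathbf x_1G'$ lie in $\mathcal A$. This pair defines a nonzero class in $H_1$ of excess greater than that of $G$. ∎

### 3.4 Conclusion

Let $d\le(\frac12-\varepsilon)g$, so that $e\ge2\varepsilon g$, and let $g$ be large. For homogeneous $M\in\mathcal A$, write $d_M,e_M,n_M=d_M-e_M$ for its degrees and $\bar M$ for its image in $\mathbb C[y]$. Let $J_a$ be the span of the $\bar M$ with $n_M\ge a$. Then
$$J_aJ_b\subset J_{a+b},\qquad\mathbb C[y]_{\ge a}\subset J_a\subset I_a.$$

If $F\in\mathcal P_d\cap J_n$, then $q^gF$ is a combination of elements $q^{n_M-n}\mathbf x_1^{d-d_M}M$, so it lies in $\mathcal A[\mathbf x_1^{-1}]$. It also lies in $\mathcal A[q^{-1}]$. By Lemma 3.3,
$$\mathcal P_d\cap J_n\subset S_{g,d}.\tag{10}$$

Lemma 3.3 also shows that $J_a$ is spanned by $\bar M$ with $n_M\ge a$ and excess at most $C$. If such an $M$ has $n_M<n$, then
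$$e_M\le\frac{\varepsilon n+C}{1-\varepsilon}\le e-2,$$
and so $d_M\le d$. Hence $\mathcal P_d\to\mathbb C[y]/J_n$ is onto, which proves the first half of (4).

Working modulo $\mathcal O_{\ge n}$, we prove $\mathfrak zJ_a\subset S_{g,d}+J_n$ by descending induction on $a\ge0$. It is clear for $a\ge n$. Take $M$ as above with $n_M=a<n$. Then
$$\mathbf x_1^{e-e_M-2}\,M\,\mathbf F_{\mu,n-a+2}\in S_{g,d}\,q^g.$$
By Proposition 2.2, for $m\equiv2$ mod $3$, the element $p_m\bar M$ is a combination of these classes modulo $\mathfrak zJ_{a+1}+J_n$. This completes the induction.

The case $a=0$ gives $I_n\subset S_{g,d}+J_n$. Together with (10), this proves (4). ∎

## 4 Proof of Theorem 1

By Theorem 2, every relation on $\mathcal M_g$ is a unique combination of the $\mathsf{FZ}_\sigma$ with $|\sigma|<n$. After subtracting Faber–Zagier relations, we must exclude a nonzero relation $\sum c_\sigma\mathsf{FZ}_\sigma$ in which all $|\sigma|\equiv n$ mod $2$. Suppose there is one, and let $W\le n-2$ be the largest $|\sigma|$ occurring.

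From now on, $p_m=0$ for $m\equiv2$ mod $3$, and $f=A+\sum p_m\Psi_m$. Let $\Phi=\sum c_\sigma[\,\cdot\,]_{p^\sigma}$, $s=s_f$ and $r_i=s_{T^if}/s$. Multiply the relation by $\mathsf E(1+\sum t_iT^i)$, apply (1), and expand in the $t_i$. We obtain
$$\Phi\operatorname*{Res}_{X=0}s^{2-2g}Q(r)\,dX=0\tag{11}$$
for every polynomial $Q(r_1,r_2,\dots)$ of weight $d'=g-2-d$.

### 4.1 Deformation of the $x_j$

Let $X=v^4-\xi v^2$, and set
$$Y=\sum_if_i\int_0^v\frac{(X-v'^4+\xi v'^2)^i}{i!}\,dv'.$$
The expression in parentheses equals $(v^2-v'^2)(v'^2+X/v^2)$. So $Y/v$ is a power series in $v^4$ and $X$, and inversion gives
$$\xi=\sum_{j\ge-1}x_j(X)Y^{4j+2}.$$
The $x_j(X)$ are power series, with $x_j(0)=f_0^{-4j-2}x_j$ for $j\ge1$.

Expanded at $\xi=\infty$, we have $v=\sum\beta_j\xi^{-2j-1/2}\partial_X^{-j}z$ for constants $\beta_j$. Hence
$$Y=\sum_if_i\partial_X^{-i}v=\sum_j\beta_j\xi^{-2j-1/2}s_{T^jf}.$$
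It follows that $x_j(X)=s^{-4j-2}Q_j(r)$ for a polynomial $Q_j$ of weight $j+1$.

The equation $4Y_{\xi\xi}=(2\xi\partial_\xi+1)Y_X$ holds for $v$, and so for $Y$. Integrating once in $\xi$ and passing to the variables $(Y,X)$ gives
$$\xi_YR-2\xi R_Y=4,\qquad R=\int\xi_X\,dY.\tag{12}$$
Both constants of integration are fixed by parity in $Y$.

Say that a series in $\mathbb C[u][[p]]$ has *type $l$* if its $p^\sigma$ coefficient has degree at most $|\sigma|+l$ and parity $|\sigma|+l$. By (5), $s/\sin\theta$ has type $0$ and $r_i$ has type $3i$. The coefficients of $x_j(X)$ are regular at $u=1$, hence at $u=-1$ by parity. So $x_j(X)$ has type $1-j$. At $p=0$, we have $x_0(X)=u$ and $x_1(X)=-1$.

Let $\partial=d/du$. Let $y_j^0$ be the leading form of $y_j$, and let $\pi_j$ be the coefficient of $t^j$ in $\log(1+\sum y_i^0t^i)$.

**Lemma 4.1.** *For $j\ge1$, $\partial^bx_{j+1}(X)$ has order at least $j+b$. Moreover, $\pi_{j+2}$ is a $\mathbb C[p]$-linear combination of the weight $j+b$ parts of $\partial^bx_{j+1}(X)$ for $b=1,2$.*

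*Proof.* The first claim follows from the type. For the second, keep only the terms of maximal allowed degree in $u$. Then $\xi$ becomes a series equal to $\xi_0$ at $u=0$, and $\partial X$ becomes a multiple of $u^2$. By (12),
$$\partial\xi=(c_0+c_1u)(\xi^{1/2})_Y\quad\bmod u^2,$$
where $c_0$ is a nonzero constant and $c_1\in\mathbb C[p]$. So, at $u=0$,
$$\partial^2\xi=\frac{c_1}{c_0}\,\partial\xi+\frac{c_0^2}4(\log\xi_0)_{YY}.$$
Compare the coefficients of $Y^{4j+6}$. ∎

### 4.2 Active partitions

Let $\mathcal R$ be the ring of Laurent series in $u-1$ over $\mathbb C[p]/(\text{weight}>W)$. Define
$$\mathbf y_j=\frac{Q_{j+1}Q_0^j}{Q_1^{j+1}},\qquad\eta=\frac{Q_1}{Q_0^2},\qquad\mathsf D(G)=\Phi\operatorname*{Res}_{u=1}G\,s^{2-2g}Q_0^{d'}dX.$$
Then $\eta$ is a unit power series times $u-1$. The element $\mathbf y_j$ is a unit multiple of $x_{j+1}(X)$, and its weight $j$ part is $u^jy_j^0$. So the elements of order at least $a$ are spanned over $\mathbb C((\eta))$ by the monomials $\mathbf y^\lambda=\prod\mathbf y_{\lambda_i}$ with $|\lambda|\ge a$.

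Call a partition $\lambda$ *active* if $\mathsf D(\mathbf y^\lambda\eta^m)\ne0$ for some $m\in\mathbb Z$. Active partitions have size at most $W$, and one of them has size $W$.

**Lemma 4.2.** *An active partition satisfies $\ell(\lambda)+2(W-|\lambda|)+2\ge e$.*

*Proof.* By (11), $\mathsf D(\mathbf y^\lambda\eta^m)=0$ for
$$|\lambda|+\ell(\lambda)\le m\le(d'+|\lambda|)/2.$$
These are at least $e-\ell(\lambda)$ integers, all less than $d$. For $m>d$, there is no pole.

Put $\Delta=W-|\lambda|$. Up to the $m$-th power of a nonzero constant, the form whose residue is taken is
$$(1-u^2)^{m-d-1}u^{d'+|\lambda|-2m}\,G(u,m)\,du.$$
By the types, $G$ has degree at most $\Delta$ in $m$, and its exponents in $u$ lie in $[-\Delta,\Delta+2]$. Since $|\sigma|\equiv n\equiv d'$ mod $2$, the total exponent of $u$ is even. For $m\le d$,
$$\operatorname*{Res}_{u=1}\,(u^2-1)^{m-d-1}u^{2a-2m}du=\frac{\Gamma(a-m+\frac12)}{2\,(d-m)!\,\Gamma(a-d+\frac12)}.$$
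So $\mathsf D(\mathbf y^\lambda\eta^m)$ is a nowhere vanishing function of $m\le d$ times a polynomial of degree at most $2\Delta+2$. If $e-\ell(\lambda)>2\Delta+2$, that polynomial is zero. ∎

Active partitions of nearly maximal size thus have many parts. We now use integration by parts to trade small parts for large ones.

Fix integers $k\ge2/\varepsilon$ and $K\ge8/\varepsilon$. For $J'\ge k$, let
$$\Theta_{J'}(\lambda)=K|\lambda|+\sum_{k\le\lambda_i<J'}\lambda_i.$$
Let $N_J(\lambda)$ be the number of parts of size at least $J$.

**Lemma 4.3.** *Let $J\ge J'\ge k$. Among active partitions, choose $\lambda$ maximizing*
$$\Theta=\Theta_{J'}+16(K+J')N_J,$$
*and, subject to this, maximizing $N_k$. Then $\lambda$ has fewer than $16k^3J(2N_J(\lambda)+1)$ parts less than $k$.*

*Proof.* View the $\pi_j$ as polynomials in independent variables $y_i^0$, and set $y_i^0=0$ for $i\ge k$. They become multiples of the power sums of $k-1$ numbers. Any $k-1$ consecutive ones have no common zero but the origin, so they form a regular sequence. Hence $\pi_{J+2},\dots,\pi_{J+k}$ generate everything in weights at least $M=2kJ$.

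By Lemma 4.1, for each $i<k$ there is an identity in $\mathcal R$,
$$\mathbf y_i^M=\sum_{j=J}^{J+k-2}\sum_{b=1}^2a_{jb}\,\partial^bx_{j+1}(X)+\sum_{j\ge k}a_j\mathbf y_j+a,\tag{13}$$
in which $a_{jb}$, $a_j$ and $a$ have orders at least $iM-j-b$, $iM-j$ and $iM+1$.

Let $l=2N_J(\lambda)+1$, and suppose the part $i$ occurs at least $8klM$ times in $\lambda$. Substitute the $8kl$-th power of (13) in $\mathbf y^\lambda\eta^m$. A term involving $a$ or some $a_j\mathbf y_j$ expands in partitions which retain all parts $\ge k$ of $\lambda$. These have larger $\Theta$, or equal $\Theta$ and larger $N_k$, so $\mathsf D$ kills the term.

Every other term contains $(\partial^bx)^{4l}$ for some $x=x_{j+1}(X)$ with $j\ge J$. By Ritt's lemma [Ka, Ch. I], $(\partial x)^{2l-1}$ lies in the differential ideal generated by $x^l$. Applying it twice gives
$$(\partial^bx)^{4l}=\sum_{h\le8l}G_h\,\partial^h(x^l),$$
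with each $G_h$ a homogeneous differential polynomial of degree $3l$ in $x$.

In the residue defining $\mathsf D$, move the derivatives off $x^l$. The derivation $\partial$ does not lower order. So the result expands in partitions $\lambda'$ such that:

- $|\lambda'|\ge|\lambda|-8l$;
- $N_J(\lambda')\ge l$;
- $\lambda'$ contains all but at most $8l$ of the parts of $\lambda$ in $[k,J')$.

Since $l-N_J(\lambda)>l/2$, we get $\Theta(\lambda')>\Theta(\lambda)$, and $\mathsf D$ kills these terms too. This contradicts the activity of $\lambda$. So each $i<k$ occurs fewer than $8klM=16k^2Jl$ times. ∎

### 4.3 Conclusion

Let $\mathsf m(J')$ be the maximum of $\Theta_{J'}$ over active partitions. Since $W\le g/2$,
$$KW\le\mathsf m(J')\le KW+g/2.\tag{14}$$
Set
$$\epsilon'=\frac{\varepsilon}{128k^3},\qquad J=\Big\lceil\frac{16(K+J')}{\epsilon'}\Big\rceil,\qquad J''=\Big\lceil\frac J{\epsilon'}\Big\rceil.$$
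Take $\lambda$ as in Lemma 4.3, with $g$ large compared with $J''$. As $N_J\le g/J$, we have
$$\Theta_{J'}(\lambda)\ge\mathsf m(J')-\epsilon'g.$$
By (14), $K(W-|\lambda|)\le g$. Also $N_k(\lambda)\le\varepsilon g/4$. Since $e\ge2\varepsilon g$, Lemma 4.2 shows that $\lambda$ has at least $\varepsilon g$ parts less than $k$.

Lemma 4.3 now gives $JN_J(\lambda)\ge3\epsilon'g$. At most $g/J''$ parts are as large as $J''$, so the parts in $[J,J'')$ sum to at least $2\epsilon'g$. Therefore
$$\mathsf m(J'')\ge\mathsf m(J')+\epsilon'g.$$

Start from $J'=k$ and repeat this step $\lceil1/\epsilon'\rceil$ times. All the thresholds depend only on $\varepsilon$, so for large $g$ we contradict (14).

Hence the Faber–Zagier relations are a basis of the relations in cohomology. They hold in Chow, so $R^d(\mathcal M_g)\to RH^d(\mathcal M_g)$ is an isomorphism. This proves Theorem 1. ∎
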